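\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\RM}{\mathbb R}
\newcommand{\CM}{\mathbb C}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\HM}{\mathbb H}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\age}{age}

\begin{document}
\title{Universal counterexamples to positive mass theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

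\begin{abstract}
Positive mass theorems have been proved for many non-Euclidean geometries at infinity, under hypotheses on the interior of the manifold. We show that, without such hypotheses, failure is the rule. Any ball which is sufficiently collapsed with bounded geometry contains a counterexample to quasi-local positivity. Hence the positive mass theorem fails for every Ricci-flat model with quadratic curvature decay and less than Euclidean volume growth. Moreover, the generalized positive action conjecture of Hawking and Pope fails, in each dimension, for all but finitely many groups at infinity. It fails as soon as the group has a non-trivial central element whose rotation angles add up to less than $2\pi$, in particular for all cyclic groups of order larger than $(n/2)!$.
\end{abstract}

\maketitle

\section*{Introduction}

The positive mass theorem of Schoen and Yau \cite{SY} and Witten \cite{W1} singles out Euclidean space as a ground state among manifolds of nonnegative scalar curvature. It is now known in every dimension and for every topology, see \cite{BHHSZ,BW} and the references therein. From the start, one has asked which other Ricci-flat spaces share this property. Hawking and Pope \cite{HP} raised the question for quotients of Euclidean space, and Witten \cite{W2} for Kaluza-Klein vacua. The spinorial proof adapts to many of these geometries \cite{Dahl,Dai,Mi,Na}, and Herzlich \cite{He} has shown that the mechanism behind it, by which mass arises as a boundary term, is common to all Weitzenb\"ock formulas. These extensions all require something of the interior of the manifold, for instance a spin structure compatible with a parallel spinor at infinity.

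For Euclidean ends, the spin condition turned out to be a limitation of the method. The purpose of this paper is to show that the situation is the opposite for most other ends. The counterexamples known so far came in special families, built from a global circle symmetry or from K\"ahler geometry. We prove that there is a local cause of failure, which needs neither: a short geodesic loop in a region of bounded geometry. We also give an explicit criterion for quotients of Euclidean space. In each dimension, this settles the question of Hawking and Pope, negatively, for all groups but a finite number. We do not decide the remaining cases, and we end with a conjecture about them.

\section{Model ends, mass, and the Witten bubble}\label{sec:mass}

Throughout the paper, $n\geq 3$. Mean curvatures are computed with the outer normal, so that $H=n-1$ for the unit ball of $\RM^n$.

\begin{defi}
A \emph{model} $(X,g_0)$ is either a complete, connected, non-compact, scalar-flat $n$-manifold, or a flat cone $\RM^n/\Gamma$, where $\Gamma\subset \mathrm O(n)$ is finite and acts freely on the unit sphere. Let $(M,g)$ be a complete manifold, identified with $X$ outside compact sets. Its \emph{mass} relative to $X$ is
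\begin{equation}\label{eq:mass}
m(g)=\lim_{i\to\infty}\int_{\partial D_i}(\diver_0 g-d\tr_0 g)(\nu)\,d\!\vol_0 ,
\end{equation}
where $(D_i)$ is an exhaustion by compact domains, whenever this limit exists.
\end{defi}

If $X=\RM^n/\Gamma$ and $g-g_0$ has the usual decay, $M$ is called asymptotically locally Euclidean (ALE) with group $\Gamma$, and \eqref{eq:mass} is its ADM mass \cite{Ba}. A positive mass theorem for $X$ asserts that $\Scal_g\geq0$ implies $m(g)\geq 0$, and that zero mass forces $g$ to be Ricci-flat. The following objects, which go back to Lohkamp \cite{Lo}, contradict such a statement whatever decay conditions are chosen.

\begin{defi}
A \emph{compact modification} of a model $X$ is a smooth, complete, connected manifold $(M,g)$ which is isometric to $X$ outside compact sets, and whose scalar curvature is nonnegative and not identically zero.
\end{defi}

We recall in Lemma \ref{lem:negative} that a compact modification is conformal to a scalar-flat metric of negative mass, as soon as $X$ has a decaying harmonic function.

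The basic example comes from Witten's bubble of nothing \cite{W2}, in the form studied by Brill and Pfister \cite{BP} and Brill and Horowitz \cite{BH}. Let $X=S^1\times\RM^{n-1}$. Let $D$ be a spherical cap, smaller than a hemisphere, whose boundary has the length of $S^1$, and let $\kappa>0$ be the geodesic curvature of $\partial D$. The manifolds
\begin{equation}\label{eq:witten}
\Omega=S^1\times B^{n-1}(R),\qquad W=D\times S^{n-2}(R)
\end{equation}
have isometric boundaries, with mean curvatures $(n-2)/R$ and $\kappa$. The scalar curvature of $W$ is positive. If $R$ is large, replacing $\Omega$ by $W$ also creates positive curvature along the seam.

The first ALE metrics of negative mass were found by LeBrun \cite{Le}. Many more scalar-flat K\"ahler examples are now known \cite{AR,HL,LV}, and their mass is given by the formula of Hein and LeBrun \cite{HL}. These works concern surfaces, line bundles, weighted projective spaces and certain of their resolutions. On the positive side, the spin condition may be traded for the incompressibility of the end \cite{CLSZ,DS,Zhu}. In the physics literature, bubbles of nothing are expected to be a very general phenomenon \cite{GMSV}. Theorem \ref{theo:collapse} below confirms this for all collapsed geometries with bounded curvature.

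Section \ref{sec:setting} contains the gluing and conformal tools. The two main theorems are stated in Section \ref{sec:main}, where the first is reduced to the case of flat manifolds. They are proved in Sections \ref{sec:flat} and \ref{sec:rotation}. Their consequences are drawn in Section \ref{sec:appli}.

\section{General setting}\label{sec:setting}

We write $L=-c_n\Delta+\Scal$ for the conformal Laplacian, with $c_n=\tfrac{4(n-1)}{n-2}$. The metric $u^{4/(n-2)}g$ has scalar curvature $u^{-(n+2)/(n-2)}Lu$. Along a boundary where $u=1$, its mean curvature is $H+\tfrac{c_n}{2}\partial_\nu u$.

The next definition retains what matters in \eqref{eq:witten}.

\begin{defi}
Let $\Omega$ be a compact connected domain with smooth non-empty boundary in $(X,g_0)$. A \emph{bubble} on $\Omega$ is a compact connected manifold $(W,h)$ of positive scalar curvature, together with an isometry $\partial W\to\partial\Omega$ under which $H_h>H_{g_0}$. It is \emph{elementary} if $W$ is obtained from $\Omega$ by surgeries along finitely many circles in its interior.
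\end{defi}

A bubble violates the quasi-local inequality that Shi and Tam \cite{ST} proved for convex Euclidean domains. The notion is invariant under rescaling. We shall use two standard facts.

\begin{enumerate}
\item[(P)] Let $(W,h)$ be compact with boundary metric $\gamma$, and let $\gamma'$ be $C^2$-close to $\gamma$. Adding to $h$ a cut-off of $\gamma'-\gamma$ in a collar gives a metric which is $C^2$-close to $h$ and induces $\gamma'$. In particular, if $\Omega$ carries a bubble for $g_0$, it carries one, on the same manifold $W$, for every metric $C^2$-close to $g_0$.

\item[(G)] Let two manifolds be glued by an isometry along compact boundary components. Assume that $\Scal>\sigma$ on both sides of the seam, for some constant $\sigma$, and that the sum of the two mean curvatures is positive. Then the metric can be smoothed in an arbitrarily small neighbourhood of the seam, keeping $\Scal>\sigma$ there.
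\end{enumerate}

Fact (G) follows from \cite[Theorem 5]{BMN}, after identifying collars by normal coordinates. The smoothing in that paper is an explicit expression in the two metrics and a defining function of the seam, and its estimates are pointwise. It therefore applies unchanged to orbifolds.

\begin{lemm}\label{lem:insert}
Assume that $\Scal_{g_0}\geq\sigma$ for a constant $\sigma\leq0$, and that $\Omega$ carries a bubble $W$. Then $(X\setminus\Omega)\cup W$ has a smooth metric with $\Scal\geq\sigma$, strictly on $W$, which equals $g_0$ outside any prescribed neighbourhood of $\Omega$.
\end{lemm}

\begin{proof}
Let $s$ be the distance to $\Omega$. Set $w=e^{-1/(s_0-s)}$ for $s<s_0$, and $w=0$ elsewhere. If $s_0$ is small, then $\Delta w>|\sigma| w$ on $\{0\leq s<s_0\}$. For small $\delta>0$, the metric $(1-\delta w)^{4/(n-2)}g_0$ thus has $\Scal>\sigma$ on this set, and equals $g_0$ beyond it. Its induced metric and mean curvature along $\partial\Omega$ tend to those of $g_0$ as $\delta\to0$. We conclude with (P) and (G).
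\end{proof}

Thus a bubble in a model gives a compact modification. The converse is contained in the next lemma.

\begin{lemm}\label{lem:dirichlet}
Let $(N,g)$ be a compact connected manifold, or orbifold, with smooth non-empty boundary. Assume that $\Scal\geq0$ and $\Scal\not\equiv0$. Then some conformal metric has positive scalar curvature, the same boundary metric, and strictly larger mean curvature.
\end{lemm}

\begin{proof}
Solve $L\varphi=0$ with $\varphi=1$ on $\partial N$, and $Lw=1$ with $w=0$ on $\partial N$. By the maximum principle, $0<\varphi<1$ in the interior and $\partial_\nu\varphi>0$. Use the conformal factor $\varphi+\eta w$ with $\eta>0$ small.
\end{proof}

\begin{lemm}\label{lem:negative}
Let $(M,g)$ be a compact modification of a model $X$. Assume that the complement of a compact set in $X$ carries a positive harmonic function $\mathcal G$ tending to $0$ at infinity. Then $g$ is conformal to a complete scalar-flat metric which is asymptotic to $g_0$ and has negative mass.
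\end{lemm}

\begin{proof}
On an exhaustion of $M$, solve $L\varphi_i=0$ with boundary value $1$. The maximum principle gives $0<\varphi_i\leq1$, and $1-\varphi_i\leq C\mathcal G$ outside a fixed compact set. A subsequence converges to a solution of $L\varphi=0$ with $0<\varphi<1$ and $\varphi\to1$ at infinity. Let $\psi=\varphi^{4/(n-2)}$. The metric $\psi g$ is complete and scalar-flat, and its integrand in \eqref{eq:mass} is $-(n-1)\partial_\nu\psi$.

If $s$ is a regular value of $\varphi$ close to $1$, then
$$c_n\int_{\{\varphi=s\}}\partial_\nu\varphi=\int_M\Scal_g\,\varphi=:\mu>0 .$$
The mass integral over $\{\varphi=s\}$ is thus $-s^{(6-n)/(n-2)}\mu$, which tends to $-\mu$. By the coarea formula, $|d\varphi|^2$ is integrable. Hence so is $\Delta\psi$, and every exhaustion gives the same limit.
\end{proof}

For $X=\RM^n/\Gamma$, one takes $\mathcal G=|x|^{2-n}$, and the resulting metric is ALE of order $n-2$. For $X=Y\times\RM^k$ with $Y$ closed and $k\geq3$, one takes $\mathcal G=|x|^{2-k}$.

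\section{Main statements}\label{sec:main}

Our first result is local. It assumes no symmetry and no sign on the curvature.

\begin{theo}\label{theo:collapse}
For every $n\geq3$, there is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $(X,g_0)$ be a connected Riemannian $n$-manifold. Let $B$ be the closed ball of centre $x$ and radius $r$, assumed to be compact and different from $X$. Suppose that
$$|\Rm|\leq r^{-2}\ \text{ and }\ |\nabla\Ric|\leq r^{-3}\ \text{ on } B,\qquad \inj(x)<\varepsilon r .$$
Then some domain in the interior of $B$ carries an elementary bubble.
\end{theo}

In other words, a Ricci-flat manifold can satisfy a positive mass theorem for all topologies only if its injectivity radius is everywhere bounded below by a fixed multiple of its curvature radius.

The constant $\varepsilon(n)$ comes from a compactness argument. For flat cones, we can give an explicit threshold. If $\gamma\in\mathrm{SO}(2d)$ has eigenvalues $e^{\pm2\pi i v_j}$, with $0\leq v_j\leq\tfrac12$, we set
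$$\age(\gamma)=v_1+\dots+v_d .$$
Thus $2\pi\age(\gamma)$ is the sum of the rotation angles of $\gamma$. This is a real form of the age in the Reid-Tai criterion \cite{Re}: it does not refer to any complex structure.

\begin{theo}\label{theo:age}
Let $n=2d\geq4$, and let $\Gamma\subset\mathrm{SO}(n)$ be a finite group acting freely on the unit sphere. If the centre of $\Gamma$ contains an element $\gamma\neq1$ with $\age(\gamma)<1$, then $\RM^n/\Gamma$ has a compact modification. Hence there is a complete, one-ended, scalar-flat ALE manifold with group $\Gamma$ and negative mass.
\end{theo}

The proof of Theorem \ref{theo:collapse} has two parts. The first reduces it to the following special case, and the second, in the next section, treats that case.

\begin{prop}\label{prop:flat}
Every complete, non-compact flat $n$-manifold other than $\RM^n$ contains a domain carrying an elementary bubble.
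\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:collapse}, assuming Proposition \ref{prop:flat}]
Suppose that there are counterexamples $(X_i,g_i,x_i,r_i)$ with $\inj(x_i)/r_i\to0$. Rescale them so that $\inj(x_i)=1$. Then $r_i\to\infty$. For large $i$, there is no conjugate point within distance $2$ along the geodesics from $x_i$. By Klingenberg's lemma, there is a geodesic loop of length $2$ at $x_i$.

By \cite{CGT}, the injectivity radius is uniformly bounded below at bounded distance from $x_i$. The bounds on $\Ric$ and $\nabla\Ric$ then give a subsequence converging in the pointed $C^{2,\alpha}$ topology \cite{HH}. The limit $Z$ is complete and flat. It is not compact, because $X_i$ has points at distance $r_i$ from $x_i$. It contains a geodesic loop of length $2$, so it is not $\RM^n$.

By Proposition \ref{prop:flat}, some domain $\Omega\subset Z$ carries an elementary bubble. For large $i$, this domain embeds in the interior of the ball of centre $x_i$ and radius $r_i$, and the pulled-back metrics converge in $C^2$. By (P), its image carries an elementary bubble. This is a contradiction.
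\end{proof}

\section{Construction for a flat manifold}\label{sec:flat}

A flat manifold need not have any circle factor, or even any local circle symmetry on a large ball, so \eqref{eq:witten} cannot be used directly. We shall first shrink some directions until a bubble appears. We then gather many copies of this bubble into a wall, whose mean curvature is large enough to pay for undoing the shrinking.

\subsection*{Undoing a collapse}
Let $(Y,h)$ be a closed connected scalar-flat manifold. Assume that $TY=E\oplus E'$ is a parallel orthogonal splitting, where $E$ has rank $e\geq1$ and flat leaves. The metrics
$$h_t=t^2\,h|_E+h|_{E'}$$
are then scalar-flat. Let $k\geq1$ and $n=\dim Y+k$.

\begin{lemm}\label{lem:undo}
If a domain in $(Y,h_t)\times\RM^k$ carries an elementary bubble for some $t\in(0,1)$, then so does a domain in $(Y,h)\times\RM^k$.
\end{lemm}

\begin{proof}
\emph{The wall.} In this step $Y$ has the metric $h_t$. By Lemma \ref{lem:insert}, there are $\rho>0$ and a modification $N$ of $Y\times B^k(\rho+1)$, supported in $Y\times B^k(\rho)$, with $\Scal\geq0$ and $\Scal\not\equiv0$. Let $\psi$ solve $L\psi=0$ on $N$, with $\psi=1$ on $\partial N$. Then $\psi<1$ in the interior, so that $\psi\leq1-\delta$ on $Y\times\{|x|=\rho+\tfrac12\}$ for some $\delta>0$.

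Let $R$ be large. On the sphere of radius $R-\rho-1$ in $\RM^k$, choose a maximal family of points $p$ whose mutual distances exceed $2\rho+2$. In $Y\times B^k(R)$, replace each $Y\times B^k(p,\rho+1)$ by a copy of $N$, and call the result $M_R$. Let $\varphi$ solve $L\varphi=0$ on $M_R$, with $\varphi=1$ on $\partial M_R$. Then $0<\varphi\leq1$, and therefore $\varphi\leq\psi$ on each copy of $N$.

The shell $Y\times\{R-1<|x|<R\}$ has not been modified, and $1-\varphi$ is nonnegative and harmonic on it. It is at least $\delta$ over each point $(R-\tfrac12)\,p/|p|$. Every point of the middle sphere $\{|x|=R-\tfrac12\}$ is joined to one of these by a path in that sphere, of length bounded independently of $R$. The Harnack inequality gives $1-\varphi\geq\delta'$ over the whole middle sphere. Comparison with a radial harmonic function on $\{R-\tfrac12\leq|x|\leq R\}$ then gives $\partial_\nu\varphi\geq\delta''$ on $\partial M_R$. The positive constants $\delta'$ and $\delta''$ do not depend on $R$.

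Perturbing $\varphi$ as in Lemma \ref{lem:dirichlet}, we get a metric of positive scalar curvature on $M_R$ such that
$$\partial M_R=(Y,h_t)\times S^{k-1}(R),\qquad H>c ,$$
where $c>0$ does not depend on $R$.

\emph{The collar.} Choose a function $y$ on an interval $[0,l]$ with $y'>0$, $y''<0$ and
$$y(0)=t^{(e+1)/2},\qquad y(l)=1,\qquad \frac{2e}{e+1}\,\frac{y'(0)}{y(0)}<c .$$
This is possible if $l$ is large, and the choice does not involve $R$. Let $f=y^{2/(e+1)}$, and consider the metric $ds^2+h_{f(s)}+g_{S^{k-1}(R)}$ on $[0,l]\times Y\times S^{k-1}$. Its scalar curvature, and the mean curvature of its slices in the direction $\partial_s$, are
$$-\frac{4e}{e+1}\,\frac{y''}{y}+\frac{(k-1)(k-2)}{R^2}>0\qquad\text{and}\qquad \frac{2e}{e+1}\,\frac{y'}{y}\,.$$
By (G), we may glue this collar to $M_R$ along $s=0$. The resulting manifold has positive scalar curvature. Its boundary is $(Y,h)\times S^{k-1}(R)$, with mean curvature $\tfrac{2e}{e+1}y'(l)$. This exceeds $(k-1)/R$ when $R$ is large, so we have a bubble on $(Y,h)\times B^k(R)$. It is elementary, since $N$ was obtained by surgeries along circles.
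\end{proof}

\subsection*{The proof for a product}
We prove Proposition \ref{prop:flat} for $Y\times\RM^k$, where $Y$ is closed and flat of positive dimension and $k\geq1$. We keep $n$ fixed and argue by induction on $j=\dim Y$. The case $j=1$ is \eqref{eq:witten}.

Let $j\geq2$ and $Y=\RM^j/\Pi$. By a theorem of Hiss and Szczepa\'nski \cite{HS}, the holonomy representation of a closed flat manifold of dimension at least $2$ is reducible over $\mathbb Q$. (It is used in the same way, to collapse flat manifolds, in \cite{BDP}.) There is thus a proper non-zero subspace $E\subset\RM^j$, invariant under the holonomy and spanned by vectors of the translation lattice. Let $E'$ be its orthogonal complement.

The lattice projects onto a lattice of $E'$, so $\Pi$ acts on $E'$ through a discrete group. The kernel of this action acts freely and cocompactly on $E$. The quotient $Y'$ is a closed flat manifold, with $1\leq\dim Y'<j$. Choose a small ball in $E'$ which is disjoint from its other translates under the discrete group. The part of $Y$ lying over it is the Riemannian product of $Y'$ with this ball. For the metric $t^{-2}h_t$, the factor $Y'$ is unchanged and the radius of the ball is multiplied by $1/t$.

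Any compact subset of $Y'\times\RM^{n-\dim Y'}$ therefore embeds isometrically in $(Y,t^{-2}h_t)\times\RM^k$ when $t$ is small. By induction and rescaling, $(Y,h_t)\times\RM^k$ contains a domain with an elementary bubble. Lemma \ref{lem:undo} completes the induction.\qed

\subsection*{The proof for a twisted product}
Let now $Z=\RM^n/\Pi$ be as in Proposition \ref{prop:flat}. By the structure theory of flat manifolds \cite[Chapter 3]{Wo}, there is an orthogonal splitting $\RM^n=V\times V'$, with both factors non-zero, such that
$$\gamma(v,w)=(A_\gamma v+b_\gamma,\ \rho_\gamma w)\qquad\text{for }\gamma\in\Pi ,$$
and $\Pi$ acts freely and cocompactly on $V$. The group $\Pi$ is infinite and virtually abelian, and the $A_\gamma$ form a finite group $A$. The closure $K$ of $\rho(\Pi)$ in $\mathrm O(V')$ has a torus as its identity component.

Assume first that $K$ is finite, and choose $w\in V'$, $w\neq 0$, with trivial stabilizer. For some $c>0$ and all $t>0$, the ball of centre $tw$ and radius $ct$ in $V'$ is disjoint from its other translates under $K$. Hence $Z$ contains the product of $V/\ker\rho$ with an arbitrarily large ball, and the previous case applies.

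In general, a torus acting linearly and effectively acts freely at a generic vector. We may thus choose a unit vector $w\in V'$ with finite stabilizer $K_w$. Let $z_t\in Z$ be the image of $(0,tw)$, and let $s_t=\inj(z_t)$. Since $\Pi$ is infinite and $K$ is compact, there are elements $\gamma\neq1$ for which $|\rho_\gamma w-w|$ is arbitrarily small. As
$$2s_t\leq|b_\gamma|+t\,|\rho_\gamma w-w| ,$$
we get $s_t/t\to0$ when $t\to\infty$.

Rescale $(Z,z_t)$ by $1/s_t$. As in Section \ref{sec:main}, a subsequence converges to a complete non-compact flat manifold $Z_\infty\neq\RM^n$. A based loop in $Z_\infty$ is a limit of loops at $z_t$ of length $O(s_t)$. Their classes $\gamma_t\in\Pi$ satisfy $|\rho_{\gamma_t}w-w|=O(s_t/t)$, so the $\rho_{\gamma_t}$ accumulate only in $K_w$. The holonomy group of $Z_\infty$ is therefore conjugate to a subgroup of $A\times K_w$, and is finite. By the first case, $Z_\infty$ contains a domain with an elementary bubble. By (P), so does $Z$. This proves Proposition \ref{prop:flat}, and with it Theorem \ref{theo:collapse}.\qed

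\section{Construction for a single rotation}\label{sec:rotation}

We now prove Theorem \ref{theo:age}. We first write down a compact modification with orbifold singularities, and then remove them. All orbifolds are effective.

\subsection*{An explicit orbifold}
Choose $\gamma\neq1$ of least age in the centre of $\Gamma$. It does not have the eigenvalue $1$. If it had the eigenvalue $-1$, then $\gamma^2$ would fix a vector, so that $\gamma=-1$ and $\age(\gamma)=d/2\geq1$. Hence $0<v_j<\tfrac12$ for all $j$, and there is a unique complex structure on $\RM^n$ for which
$$\gamma=\diag(e^{2\pi iv_1},\dots,e^{2\pi iv_d}).$$
Since $\gamma$ is central, $\Gamma$ is unitary and preserves the eigenspaces of $\gamma$. The one-parameter group $\diag(e^{2\pi itv_j})$ commutes with $\Gamma$, and defines a locally free action of $S^1=\RM/\ZM$ on $(\CM^d\setminus0)/\Gamma$. This action is effective, because the age of $\gamma$ is minimal.

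Write $z_j=\sqrt{2x_j}\,e^{i\theta_j}$ and $\tau=\sum v_jx_j$. The cone $\CM^d/\langle\gamma\rangle$ is toric, with lattice $\ZM^d+\ZM v$. In this lattice, $v$ is primitive by minimality, and the standard basis vectors $e_j$ are primitive because $\langle\gamma\rangle$ acts freely on the sphere. Let $O_\gamma$ be the toric orbifold with moment polyhedron
$$\mathcal P=\{x_j\geq0,\ \tau\geq1\}.$$
It is the symplectic cut of the cone, obtained from $\{\tau\geq1\}$ by collapsing the circle orbits in $\{\tau=1\}$. The group $\Gamma$ acts on it, with quotient
$$O\cong(\Sigma\times\CM)/S^1,\qquad \Sigma=S^{n-1}/\Gamma .$$

Let $c_j=1/v_j$, and define a smooth function $\lambda\geq0$ on $\mathcal P$ by
$$\sum_j\frac{x_j}{\lambda+c_j}=1 .$$
It is proper, and vanishes exactly on $\{\tau=1\}$. We set
$$\xi_j=\frac1{\lambda+c_j},\qquad y_j=\xi_jx_j,\qquad Q=\sum_j\xi_jy_j,\qquad P(\lambda)=\prod_j(\lambda+c_j).$$
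Then $\sum y_j=1$ and $\partial\lambda/\partial x_j=\xi_j/Q$. Note that $P'(0)=\age(\gamma)P(0)$.

Here is the only place where the hypothesis on the age is used in an essential way. Since $\age(\gamma)<1$, there are $\lambda_0>0$ and a smooth function $F$ on $[0,\infty)$ such that
\begin{equation}\label{eq:F}
\begin{gathered}
F(0)=P(0),\qquad F'(0)=(\age(\gamma)-1)\,P(0),\\
F''>0\ \text{ on }[0,\lambda_0),\qquad F=0\ \text{ on }[\lambda_0,\infty).
\end{gathered}
\end{equation}
The function $f=F/P$ satisfies $f(0)=1$, $f'(0)=-1$, and $0\leq f<1$ for $\lambda>0$. Consider the mutually inverse matrices
$$U_{ij}=2x_i\delta_{ij}-\frac{2f(\lambda)}{Q}\,y_iy_j,\qquad U^{ij}=\frac{\delta_{ij}}{2x_i}+\frac{f}{2(1-f)}\,\frac{\xi_i\xi_j}{Q},$$
and the metric $g=\sum U^{ij}dx_idx_j+\sum U_{ij}\,d\theta_id\theta_j$. In terms of the flat metric $g_0$,
\begin{equation}\label{eq:metric}
g=g_0+\frac{fQ}{2(1-f)}\,d\lambda^2-\frac{2f}{Q}\Big(\sum_j\xi_jx_j\,d\theta_j\Big)^2 .
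\end{equation}
This expression is invariant under the unitary groups of the eigenspaces of $\gamma$, hence under $\Gamma$. It equals $g_0$ for $\lambda\geq\lambda_0$. The ansatz belongs to the family studied in \cite{ACGT}; with an affine function $F$, it is the one behind the scalar-flat metrics of Apostolov and Rollin \cite{AR}.

\begin{lemm}\label{lem:explicit}
The metric \eqref{eq:metric} extends to a smooth K\"ahler orbifold metric on $O$, and
$$\Scal_g=\frac{2F''(\lambda)}{P(\lambda)\,Q}\,.$$
\end{lemm}

\begin{proof}
It is enough to work on $O_\gamma$. The symmetric matrix $(U^{ij})$ is the Jacobian matrix of the functions $\tfrac12\log x_i+\int^\lambda\frac{f\xi_i}{2(1-f)}\,d\lambda$. It is thus a Hessian, and $g$ is K\"ahler.

We use the criterion of \cite[Proposition 1]{ACGT}, which is local on the polyhedron. The metric extends smoothly if $U=(U_{ij})$ is smooth on $\mathcal P$ and:
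\begin{enumerate}[label=(\roman*)]
\item on each facet, with primitive inward normal $u$, one has $U(u,\cdot)=0$ and $d\big(U(u,u)\big)=2u$;
\item $U\geq0$, and its kernel at any point is spanned by the normals of the facets through that point.
\end{enumerate}
For $u=e_i$, condition (i) holds because $y_i$ is divisible by $x_i$. For $u=v$, we note that $U(\xi,\cdot)=2(1-f)y$ and $v=\xi+O(\lambda)$. Thus $U(v,\cdot)=0$ when $\lambda=0$, and
$$U(v,v)=2(1-f)Q+O(\lambda^2)=2\lambda Q+O(\lambda^2)=2(\tau-1)+O(\lambda^2).$$
Condition (ii) follows from the Cauchy-Schwarz inequality $(\sum y_jw_j)^2\leq Q\sum x_jw_j^2$ and its equality case.

By Abreu's formula \cite{Ab},
$$\Scal_g=-\sum_{i,j}\partial_i\partial_jU_{ij}=2\sum_{i,j}\partial_i\partial_j\Big(\frac fQ\,y_iy_j\Big).$$
We use $\lambda$, and the point $y$ of the standard simplex, as coordinates on $\mathcal P$. Then $x_j=(\lambda+c_j)y_j$. The vector field $T=\sum y_j\,\partial/\partial x_j$ equals $\partial_\lambda$, and $Ty_j=0$. Consequently,
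$$\sum_{i,j}\partial_i\partial_j\Big(\frac fQ\,y_iy_j\Big)=\diver\Big(\diver\Big(\frac fQ\,T\Big)\,T\Big),$$
where the divergence is taken for the Lebesgue measure $dx$. This measure is a constant multiple of $PQ\,d\lambda\,dy$. Hence $\diver(\phi T)=(PQ)^{-1}\partial_\lambda(PQ\,\phi)$ for any function $\phi$, and the last expression equals $(PQ)^{-1}(Pf)''$.
\end{proof}

By \eqref{eq:F}, the orbifold $O$ has nonnegative scalar curvature and is isometric to $\RM^n/\Gamma$ outside a compact set. Its singular set lies in $\{\lambda=0\}$, where the scalar curvature is positive.

\subsection*{Removing the singularities}
The singularities of $O$ are in general not isolated. We shall remove them by weighted blow-ups. The first lemma shows that these preserve positive scalar curvature, in the spirit of the surgery theorem of Gromov and Lawson \cite{GL}.

Let $V$ be a Hermitian space of real dimension $q$, with unit sphere $S(V)$. Let $K\subset\mathrm U(V)$ be a compact group, and $G$ a finite normal subgroup of $K$. Let a circle $C$ act locally freely on $S(V)/G$ through a central one-parameter subgroup of $K$, and on the disc $D^2$ by effective rotations. The orbifold
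$$\mathcal B=\big((S(V)/G)\times D^2\big)/C$$
has boundary $S(V)/G$, and $K/G$ acts on it. We assume that
\begin{equation}\label{eq:cases}
q\geq4,\qquad\text{or}\qquad q=2,\ \ G=\ZM_k,\ \ \mathcal B=D^2/\ZM_a\ \text{ with } a<k .
\end{equation}

\begin{lemm}\label{lem:blowup}
Let $S$ be a closed manifold in a Riemannian $n$-orbifold $(O,g)$, whose normal bundle has fibre $V/G$ and structure group $K/G$. Assume that $\Scal_g>0$ along $S$. Replace a thin tube around $S$ by the associated bundle with fibre $\mathcal B$. The new orbifold has a metric which equals $g$ outside a given neighbourhood of $S$, and has positive scalar curvature wherever it has been changed.
\end{lemm}

\begin{proof}
\emph{The fibre.} We claim that $\mathcal B$ has a $K$-invariant metric of positive scalar curvature, which induces the unit round metric on the boundary, with $H=0$ if $q\geq4$ and $H>1$ if $q=2$. For $q=2$, take the quotient by $\ZM_a$ of a spherical cap of small curvature, with boundary length $2\pi/k$ in the quotient. Its mean curvature is close to $k/a$.

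For $q\geq4$, give $D^2$ the metric of a hemisphere of radius $b$, and $\mathcal B$ the quotient metric. The horizontal spaces contain the vectors tangent to $S(V)$ and orthogonal to the orbit. By O'Neill's formula, the scalar curvature is at least $(q-2)(q-3)>0$. As $b\to\infty$, the unit collar of $\partial\mathcal B$ converges smoothly to the product $S(V)/G\times[0,1]$. For large $b$, a cut-off makes it an exact product near the boundary, and this proves the claim.

Choose a connection with group $K/G$ on the normal bundle. On the associated $\mathcal B$-bundle, consider the connection metric with base $(S,\delta^{-2}g)$. As $\delta\to0$, its local geometry converges uniformly to that of $\RM^{n-q}\times\mathcal B$. In particular, its scalar curvature has a positive lower bound.

\emph{The exterior.} Let $r$ be the distance to $S$. If $q=2$, set $u=1$ and $\alpha=0$. If $q\geq4$, set
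$$u=1+\eta\,\chi(r)\,r^{-\alpha},\qquad \alpha=\tfrac{q-1}2<q-2 ,$$
where $\chi$ is a cut-off function with small support, equal to $1$ near $0$. We have
$$\Delta r^{-\alpha}=-\alpha(q-2-\alpha)\,r^{-\alpha-2}\,(1+O(r))<0$$
near $S$. Hence $Lu>0$ on the support of $\chi$, away from $S$, for small $\eta>0$. Fix such an $\eta$, and let $\tilde g=u^{4/(n-2)}g$.

Let $g_\delta$ be the connection metric on the normal bundle, with flat fibres and base $(S,\delta^{-2}g)$. The pull-back of $\delta^{-2}g$ by $x\mapsto\exp(\delta x)$ differs from $g_\delta$ by $O(\delta)$ on $\{|x|\leq2\}$, in the $C^2$ norm of $g_\delta$. After a constant rescaling, the pull-back of $\tilde g$ is therefore
$$|x|^{-4\alpha/(n-2)}g_\delta+o(1)\qquad\text{on }\{\tfrac12\leq|x|\leq2\}.$$
At this scale, the boundary of $\{r\geq\delta\}$ has mean curvature
$$-(q-1)+\frac{2(n-1)}{n-2}\,\alpha+o(1).$$
The limit is $\tfrac{q-1}{n-2}$ if $q\geq4$, and $-1$ if $q=2$. In both cases, its sum with the mean curvature of the $\mathcal B$-bundle is positive. The two boundary metrics differ by $o(1)$ in $C^2$. For small $\delta$, we may thus apply (P) to the $\mathcal B$-bundle, and then (G).
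\end{proof}

Call an orbifold \emph{tame} if its singular set is compact, and has a neighbourhood carrying an almost complex structure and a complex line bundle on whose fibres the isotropy groups act faithfully. The orbifold $(\Sigma\times\CM)/S^1$ above is tame, the line bundle being associated with the circle bundle $\Sigma\times\CM$. The next induction is close to the one used by Ossa \cite{Os} for circle actions without fixed points.

\begin{lemm}\label{lem:resolve}
Let $(O,g)$ be a tame orbifold whose scalar curvature is positive along the singular set. Then $O$ can be turned into a smooth Riemannian manifold by changes in an arbitrarily small neighbourhood of this set, with positive scalar curvature on the changed part.
\end{lemm}

\begin{proof}
The line bundle $\mathcal L$ identifies each isotropy group with a group of roots of unity. Let $k>1$ be the largest order. The points with isotropy $\ZM_k$ form a closed manifold. Let $S$ be one of its components, and $V/\ZM_k$ the normal fibre. We may assume that the almost complex structure is $g$-orthogonal. Then
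$$V=\bigoplus_{0<a<k}V_a ,$$
where $\zeta\in\ZM_k$ acts on $V_a$ by $\zeta^a$. Take $K=\prod\mathrm U(V_a)$ and $G=\ZM_k$, and let $\CM^*$ act on $V\times\CM$ by
$$s\cdot(z,w)=\big((s^az_a)_a\,,\ s^{-k}w\big).$$
With $C=S^1/\ZM_k$, the orbifold $\mathcal B$ is a disc neighbourhood of $\{w=0\}$ in the weighted blow-up
$$\widehat V=\big((V\setminus0)\times\CM\big)/\CM^* .$$
The complement of $\{w=0\}$ in $\widehat V$ is $(V\setminus0)/\ZM_k$. Condition \eqref{eq:cases} holds, so Lemma \ref{lem:blowup} applies. The isotropy group of $[z,w]$ is contained in $\ZM_a$ for each $a$ such that $z_a\neq0$. Its order is thus less than $k$.

It remains to see that the new orbifold is tame. Near $S$, the almost complex structure can be deformed into the one induced on the normal bundle by a connection. The latter extends to the $\widehat V$-bundle, because $K$ acts holomorphically on $\widehat V$. Near $S$, the bundle $\mathcal L$ is the pull-back of $\mathcal L|_S$, so on each fibre it is $(V\times\CM)/\ZM_k$. Off the origin, this is the restriction of the line bundle on $\widehat V$ associated with the character $s\mapsto s$. That bundle is equivariant under $K\times\mathrm U(1)$, and all isotropy groups act faithfully on it. It provides the required extension of $\mathcal L$.

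Treating all the components $S$ lowers $k$, and the lemma follows by induction.
\end{proof}

Lemmas \ref{lem:explicit} and \ref{lem:resolve} give a compact modification of $\RM^n/\Gamma$. With Lemma \ref{lem:negative}, this ends the proof of Theorem \ref{theo:age}.\qed

\section{Examples of applications}\label{sec:appli}

\subsection{The generalized positive action conjecture}
This conjecture \cite{HP} predicted that scalar-flat ALE manifolds have nonnegative mass. In odd dimensions, the only possible groups are $\{1\}$ and $\{\pm1\}$. In each even dimension there are infinitely many, and the following result disposes of all but finitely many conjugacy classes.

\begin{theo}\label{theo:ALE}
Let $n=2d\geq4$. There is an integer $N(n)$ with the following property. Let $\Gamma\subset\mathrm{SO}(n)$ be a finite group acting freely on the unit sphere, and assume that one of the following holds:
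\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\Gamma|>N(n)$;
\item $\Gamma$ is cyclic and $|\Gamma|>d!$;
\item $\Gamma$ is cyclic, $n=6$ and $|\Gamma|>3$.
\end{enumerate}
Then $\RM^n/\Gamma$ has a compact modification, and $\Gamma$ is the group of a complete, one-ended, scalar-flat ALE manifold of negative mass.
\end{theo}

\begin{proof}
(i) Let $x$ be a unit vector. If $|\Gamma|$ is large, two points of its orbit are less than $\varepsilon(n)$ apart. Theorem \ref{theo:collapse} then applies to $(\RM^n\setminus0)/\Gamma$ at $x$, with $r=\tfrac12$. By Lemma \ref{lem:insert}, we get a modification of the cone, supported in $\{\tfrac14<|x|<2\}$, with $\Scal\geq0$ and $\Scal\not\equiv0$. Apply Lemma \ref{lem:dirichlet} to its part $\{|x|\leq2\}$. The result has all the properties of a bubble on $B^n(2)/\Gamma$, except that it still contains the vertex.

By the classification of spherical space forms \cite{Wo}, we may assume that $\Gamma\subset\mathrm U(d)$. Apply Lemma \ref{lem:blowup} at the vertex, with $G=\Gamma$, $K=\Gamma\cdot\mathrm U(1)$ and $C=\mathrm U(1)/(\mathrm U(1)\cap\Gamma)$. Near its singular set, the new orbifold is diffeomorphic to the complex orbifold $(\Sigma\times\CM)/C$, so it is tame. Lemma \ref{lem:resolve} now gives a smooth bubble on $B^n(2)/\Gamma$. We conclude with Lemmas \ref{lem:insert} and \ref{lem:negative}.

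(ii) Diagonalize $\Gamma$, and let $\Lambda\supset\ZM^d$ be the lattice of all $v\in\RM^d$ such that $\diag(e^{2\pi iv_j})\in\Gamma$. Its covolume is $1/|\Gamma|$. The open set $\{\sum|v_j|<1\}$ has volume $2^d/d!>2^d/|\Gamma|$. By Minkowski's theorem, it contains a non-zero point of $\Lambda$. This point is not in $\ZM^d$, so it defines a non-trivial element of age less than $1$, and Theorem \ref{theo:age} applies.

(iii) If a prime $p\geq5$ divides $|\Gamma|$, the elements of order $p$ have average age $3(p+1)/(4p)<1$. Otherwise $|\Gamma|$ is divisible by $4$, $6$ or $9$. The elements of these orders have average age $\tfrac34$, $\tfrac12$ and $\tfrac79$ respectively. Theorem \ref{theo:age} applies again.
\end{proof}

In every even dimension, this includes infinitely many subgroups of $\mathrm{SU}(d)$. For those, Witten's argument gives nonnegative mass whenever the parallel spinors at infinity belong to a spin structure of $M$ \cite{Dahl,Na}. That hypothesis therefore cannot be removed.

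\subsection{Ricci-flat manifolds with quadratic curvature decay}

\begin{theo}\label{theo:instanton}
For every $n\geq3$ and $A\geq1$, there is $v=v(n,A)>0$ with the following property. Let $X$ be a complete, connected, non-compact Ricci-flat $n$-manifold, and let $o\in X$. Assume that $|\Rm|\leq A\,\mathrm{dist}(o,\cdot)^{-2}$ outside a compact set, and that
$$\lim_{R\to\infty}R^{-n}\vol B(o,R)<v .$$
Then $X$ has a compact modification, obtained by surgeries along finitely many circles. If moreover $\int_1^\infty R\,(\vol B(o,R))^{-1}dR<\infty$, this manifold carries a complete scalar-flat metric of negative mass relative to $X$.
\end{theo}

\begin{proof}
Let $x$ be at a large distance $R$ from $o$, and let $r=R/(2\sqrt A)$. Then $|\Rm|\leq r^{-2}$ on $B(x,r)$. If $\inj(x)\geq\varepsilon(n)\,r$, volume comparison gives $\vol B(x,r)\geq c(n,A)R^n$. Since $B(x,r)\subset B(o,2R)$, this is impossible when $v$ is small. Thus Theorem \ref{theo:collapse} and Lemma \ref{lem:insert} apply. Under the last assumption, $X$ has a Green function tending to $0$ at infinity \cite{LY}, and Lemma \ref{lem:negative} applies too.
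\end{proof}

This covers all Ricci-flat manifolds of type ALF, ALG or ALH, hyperk\"ahler or not, and their analogues in higher dimensions. No knowledge of the structure of the end is needed.

\subsection{Kaluza-Klein vacua}
A product $Y\times\RM^k$ does not have decaying curvature unless $Y$ is flat, and it need not contain any collapsed ball. Lemma \ref{lem:undo} makes up for this.

\begin{theo}\label{theo:KK}
Let $Y$ be a closed connected Ricci-flat manifold with infinite fundamental group, and let $k\geq1$ with $\dim Y+k\geq3$. Then $Y\times\RM^k$ has a compact modification. If $k\geq3$, there is a complete scalar-flat manifold asymptotic to $Y\times\RM^k$ with negative mass.
\end{theo}

\begin{proof}
By the Cheeger-Gromoll theorem \cite{CG}, the universal cover of $Y$ is the product of a compact manifold with some $\RM^e$, where $e\geq1$. The Euclidean factor defines a parallel subbundle $E\subset TY$ with flat leaves. The metrics $h_t$ of Section \ref{sec:flat} are locally isometric to $h$, and their volume tends to $0$ with $t$. Their injectivity radius therefore tends to $0$, and Theorem \ref{theo:collapse} applies to $(Y,h_t)\times\RM^k$ for small $t$. We conclude with Lemmas \ref{lem:undo}, \ref{lem:insert} and \ref{lem:negative}.
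\end{proof}

For these fibres, the spin or incompressibility assumptions of \cite{CLSZ,Dai,DS} thus cannot be dropped. In the same way, Proposition \ref{prop:flat} and the Euclidean positive mass theorem \cite{BW} show that $\RM^n$ is the only complete non-compact flat manifold without a compact modification.

\subsection{Hyperbolic models}
Since the arguments are local, they also apply to quotients of hyperbolic space, for which the analogue of the rigidity theorem of Min-Oo \cite{MO} then fails. For a toral cusp, the phenomenon is familiar from the work of Horowitz and Myers \cite{HM}.

\begin{theo}
Let $X$ be either a complete non-compact hyperbolic $n$-manifold whose injectivity radius is somewhere less than a suitable constant $\varepsilon'(n)>0$, or a quotient $\HM^n/\Gamma$ with $\Gamma$ as in Theorem \ref{theo:age} or \ref{theo:ALE}. Then there is a smooth complete connected manifold, isometric to $X$ outside compact sets, such that $\Scal\geq-n(n-1)$, with strict inequality somewhere.
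\end{theo}

\begin{proof}
In the first case, Theorem \ref{theo:collapse} provides a bubble. In the second case, Lemma \ref{lem:dirichlet} and a rescaling give a bubble on the unit ball of $\RM^n/\Gamma$. Small balls around the vertex of $\HM^n/\Gamma$ converge to this ball after rescaling, so they carry bubbles by (P). In both cases, we apply Lemma \ref{lem:insert} with $\sigma=-n(n-1)$.
\end{proof}

\subsection{The remaining groups}
Our results leave finitely many groups undecided in each dimension, and we prove no positivity statement for them. The bound $N(n)$ is not effective, and Theorem \ref{theo:age} says nothing about non-central elements.

For cyclic groups, we conjecture that Theorem \ref{theo:age} is optimal: \emph{the positive mass theorem should hold for all ALE manifolds with group $\Gamma$ if every non-trivial element of $\Gamma$ has age at least $1$.} This is true for ALE K\"ahler metrics on resolutions of $\CM^d/\Gamma$. Indeed, the singularity is then canonical by the Reid-Tai criterion \cite{Re}, and the formula of \cite{HL} gives nonnegative mass. The threshold is reached by the group of $d$-th roots of unity, which is the group of Calabi's Ricci-flat metric on the canonical bundle of $\CM P^{d-1}$. For arbitrary topology, the conjecture seems to be open already for $\RM^4/\{\pm1\}$.

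\end{document}
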